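\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\shm}{\mathcal M}
\newcommand{\E}{\mathrm E}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Erc}{\E^{\mathrm b}_{\R\text{-c}}}
\newcommand{\ESt}{{}^{\mathrm{St}}\E}
\newcommand{\Eph}{{}^{\mathrm{ph}}\E}
\newcommand{\Emid}{{}^{1/2}\E}
\newcommand{\dual}{\mathrm D}
\newcommand{\drE}{\mathcal{DR}^{\E}}
\newcommand{\Dbt}{\mathcal Db^{\mathsf t}}
\newcommand{\ctens}{\mathbin{\overset{+}{\otimes}}}
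\newcommand{\rsect}{\mathrm R\Gamma}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\tone}{\xrightarrow{+1}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Stein perversity for enhanced ind-sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D'Agnolo and Kashiwara showed that the enhanced de Rham functor is exact for a middle perversity t-structure on $\R$-constructible enhanced ind-sheaves. The resulting embedding of holonomic $\D$-modules into perverse objects is not essentially surjective. We introduce a stronger perversity condition, expressed by vanishing on families of Stein open sets with plurisubharmonic weights. We prove that the functor is still exact for this condition, and that the embedding becomes an equivalence.
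\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a complex manifold. The de Rham functor identifies regular holonomic $\D_X$-modules with perverse sheaves. For modules which need not be regular, D'Agnolo and Kashiwara \cite{DK16} constructed a fully faithful functor
\[
\drE\colon \mathrm D^{\mathrm b}_\hol(\D_X)\longrightarrow\Erc(\mathrm I\C_X)
\]
with values in $\R$-constructible enhanced ind-sheaves. In \cite{DK19} they defined a generalized middle perversity t-structure $(\Emid^{\le c}(X),\Emid^{\ge c}(X))_{c\in\R}$ on the target. Their main result, \cite[Theorem 4.5.1]{DK19}, states that $\drE$ is exact. Thus it embeds $\Mod_\hol(\D_X)$ into $\Emid^0(X)$. The latter category is much larger than the image, since it does not depend on the complex structure of $X$.

Several descriptions of the image are known. Mochizuki \cite{Moc22} proved that an object belongs to the image of $\mathrm D^{\mathrm b}_\hol(\D_X)$ if its pull-backs to all holomorphic discs do. Ito \cite{Ito20} described the image by normal forms on modifications of complex strata, and restricted the t-structure to it. Kuwagaki \cite{Kuw21} built another target category, whose objects also have a prescribed exponential form. In this paper we characterize holonomic modules by vanishing conditions alone. No complex stratification, normal form or Stokes structure is assumed.

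Here is the condition. A \emph{test} on $X$ is a subanalytic family $(U_s,\vphi_s)_{s\gg0}$ of Stein open sets $U_s$ and continuous plurisubharmonic functions $\vphi_s$ on $U_s$. The $U_s$ are required to stay in a compact subset of a Stein open subset of $X$. Let $q$ and $p$ be the projections from the total space $U$ to $X$ and to the $s$-line, and let $\Ex^\vphi$ be the exponential object attached to $\vphi$. Consider the transform
\[
\Phi_{U,\vphi}(K)=p_{!!}(q^{-1}K\ctens\Ex^\vphi).
\]
For $c\in\Z$, define full subcategories of $\Erc(\mathrm I\C_X)$ by
\begin{align*}
\ESt^{\ge c}(X)&=\{K\;;\;\text{for any test, $H^j\Phi_{U,\vphi}(K)\simeq0$ near $s=+\infty$ for $j<c$}\},\\
\ESt^{\le c}(X)&=\{K\;;\;\dual K\in\ESt^{\ge-c}(X)\},
\end{align*}
where $\dual$ is the duality functor. We call the objects of $\ESt^0(X)=\ESt^{\le0}(X)\cap\ESt^{\ge0}(X)$ \emph{Stein perverse}. We show that
\[
\ESt^{\le c}(X)\subset\Emid^{\le c}(X),\qquad \ESt^{\ge c}(X)\subset\Emid^{\ge c}(X),
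\]
and that $\drE$ sends $\mathrm D_\hol^{\le c}(\D_X)$ and $\mathrm D_\hol^{\ge c}(\D_X)$ into the smaller categories. This strengthens \cite[Theorem 4.5.1]{DK19}. Our main result, Theorem~\ref{thm:main}, adds the converse: there is an equivalence
\[
\drE\colon\Mod_\hol(\D_X)\xrightarrow{\ \sim\ }\ESt^0(X).
\]
Moreover, Stein perversity can be checked locally, with pluriharmonic weights only. Neither the weights nor the parameter $s$ can be omitted. The pair $(\ESt^{\le0},\ESt^{\ge0})$ is not a t-structure in general, and no t-structure compatible with open restrictions could give such an equivalence (see \S\ref{ss:ex}).

For the constant sheaf, our vanishing condition is a form of the Andreotti--Frankel theorem. For $\C$-constructible sheaves, vanishing on Stein manifolds and the description of perversity by Morse groups are classical \cite[\S10.3]{KS90}. The analytic part of our proof adapts Skoda's argument for the tempered Dolbeault lemma \cite{Sko20} (see also \cite{Sch20}). The converse relies on Mochizuki's curve test and on Beilinson's maximal extension \cite{Bei87}, which we use in an induction on supports as in \cite{Moc14}.

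The paper has four sections.

Section~\ref{se:enh} collects some facts on enhanced ind-sheaves.

Section~\ref{se:St} introduces Stein perversity and compares it with the middle perversity.

Section~\ref{se:gen} shows that a Stein perverse object comes, off a hypersurface, from a holonomic module.

Section~\ref{se:RH} proves the vanishing theorem for holonomic modules, and then the equivalence.

\section*{Notations}

The base field is $\C$. A subset of $X\times\R^m$ is \emph{definable} if it is subanalytic and relatively compact in $X\times\overline\R{}^m$. Here $X$ may be a point. A map is definable if its graph is. We use the standard properties of this class \cite{vdD98,Cos00}: stratifications, triangulations, tubular neighborhoods, partitions of unity, definable choice and Hardt's triviality theorem. By the last one, the cohomology groups of a definable family of constructible sheaves, and the natural maps between them, are constructible in the parameter. We also use that a definable family of functions of one variable has Puiseux expansions with a common denominator, a consequence of the preparation theorem \cite{LR97}.

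We set $I=(s_0,+\infty)$ and denote slices over $s\in I$ by a subscript. \emph{Statements involving $s$ are meant for large $s$}, and we increase $s_0$ without notice. Choices made for each $s$ under definable conditions are made definably. Recall that a definable family of open sets, or of continuous functions, is then open, or continuous, on the total space.

For definable functions on $I$, we write $g\sim g'$ if $g-g'$ is bounded, and $g\prec g'$ if $g'-g\to+\infty$.

The letter $W$ denotes a bounded definable open subset of $\C^n$.

\section{Enhanced ind-sheaves}\label{se:enh}

We refer to \cite{DK16,DK19,KS16} for the general theory. Here we recall what is needed and prove three elementary lemmas.

\subsection{Models}
A locally closed definable set $S$ is always regarded as a bordered space, by means of its closure. We write $\E(S)$ for the category of $\R$-constructible enhanced ind-sheaves on it, and $\E^{\ge c}$, $\E^0$ for the standard t-structure. We omit the letter $\E$ from the operations, and write $G\otimes K$ for $\pi^{-1}G\otimes K$, where $\pi\colon S\times\R\to S$ is the projection and $G$ is a sheaf on $S$.

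Any $K\in\E(S)$ has a \emph{model}. This is a definably constructible complex $F$ on $S\times\R$ with $\C_{\{t\ge0\}}\ctens F\simeq F$ and $K\simeq\C^\E\ctens F$. If $F,F'$ are models of $K,K'$, then \cite[\S4.7]{DK16}
\begin{equation}\label{eq:hom}
\Hom(K,K')\simeq\varinjlim_{C\to+\infty}\Hom(\C_{\{t\ge-C\}}\ctens F,F').
\end{equation}
For continuous definable functions $h'\le h$, let $\Ex^h$ and $\Ex^{h\rhd h'}$ be the objects with models $\C_{\{t+h\ge0\}}$ and $\C_{\{-h\le t<-h'\}}$. They belong to $\E^0$, and there is a triangle
\[
\Ex^{h\rhd h'}\to\Ex^h\to\Ex^{h'}\tone .
\]
Its first term vanishes if and only if $h-h'$ is bounded. A finite sum of shifts of such objects is called \emph{stably free}. By \cite[Lemma 4.9.9]{DK16}, any $K$ is stably free on the strata of a definable stratification. Hence $K\simeq0$ as soon as $x^{-1}K\simeq0$ for each definable curve $x\colon I\to S$.

The \emph{sheafification} of $K$ is $\sh K=\mathcal Hom^\E(\C^\E,K)$. One has $\sh(G\otimes\Ex^h)\simeq G$. On a manifold, $\sh K$ is $\R$-constructible and
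\begin{equation}\label{eq:sh}
\sh K\simeq\mathrm R\pi_*F,\qquad \sh\dual K\simeq\dual\sh K
\end{equation}
(see \cite[\S6.6]{KS16} and \cite[\S3]{DK21}).

\subsection{Germs at infinity}
Objects of $\E(I)$ are considered as germs at $+\infty$. A model of such an object is a finite sum of shifts of sheaves $\C_{\{t+g\ge0\}}$ and $\C_{\{-g\le t<-g'\}}$, which we call its \emph{bars}. The bars which survive in $\E(I)$ are those of infinite or unbounded length.

By \eqref{eq:hom}, the space $\Hom(\Ex^g,\Ex^{h}[j])$ is $\C$ if $j=0$ and $h-g$ is bounded above, and is zero otherwise. For $N\in\E(I)$ set
\[
\gr^j_gN=\varinjlim_{g'\prec g}\Hom(\Ex^{g\rhd g'},N[j]).
\]
These are cohomological functors, and they vanish on $\E^{\ge0}$ for $j<0$. The space $\gr_g^j\Ex^h$ is $\C$ if $j=0$ and $h\sim g$, and is zero otherwise. Hence, for $g'\prec g$,
\begin{equation}\label{eq:grbar}
\gr^0_g\Ex^{g\rhd g'}\simeq\gr^1_{g'}\Ex^{g\rhd g'}\simeq\C.
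\end{equation}

In the next two lemmas, $B\subset X\times I$ is locally closed and definable, $p\colon B\to I$ is the projection, and complexes of sheaves on $B$ are definably constructible.

\begin{lemma}\label{lem:large}
Let $G$ be a complex on $B$ and $\psi$ a continuous definable function on $B$. Set
\[
m_\psi(G)=\rsect_c(\{-\eta\le\psi_s<\eta\};G_s),
\]
where $\eta>0$ is small, depending on $s$. Given $N\in\E(I)$ and $g$, one has
\[
\gr_g^j\bigl(N\ctens p_{!!}(G\otimes\Ex^{\lambda\psi})\bigr)\simeq\gr^j_g\bigl(m_\psi(G)\otimes N\bigr)
\]
for any definable function $\lambda(s)>0$ which grows fast enough.
\end{lemma}

\begin{proof}
The natural model of $p_{!!}(G\otimes\Ex^{\psi})$ has stalks $\rsect_c(\{\psi_s\ge-t\};G_s)$. So $\dim H^im_\psi(G)$ counts its bars of degree $i$ with left endpoint $0$ together with its bars of degree $i-1$ with right endpoint $0$. Replacing $\psi$ by $\lambda\psi$ multiplies all endpoints by $\lambda$. If $\lambda$ grows fast, then $\gr^*_g(N\ctens\Ex^{-\lambda c})=0$ for each nonzero endpoint $c(s)$. Thus each bar counted above contributes $\gr_g^{j-i}N$, and the other bars contribute nothing.
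\end{proof}

\begin{lemma}\label{lem:filt}
Let $\mathcal T$ be a strictly full triangulated category of complexes on $B$. Assume that $K\in\E(B)$ is obtained by finitely many cones from objects $G\otimes\Ex^{g}$, with $G\in\mathcal T$ and $g$ a function of $s$. Then $K$ is an iterated extension of objects $G_i\otimes\Ex^{g_i}$, with $G_i\in\mathcal T$ and the $g_i(s)$ pairwise inequivalent.
\end{lemma}

\begin{proof}
By \eqref{eq:hom}, $K$ has a model $F$ obtained by cones from complexes $\pi^{-1}G\otimes\C_{\{t+g\ge0\}}$, after adding constants to the $g$'s. Let $g_1\succ\dots\succ g_r$ represent their classes. Choose $a_i$ with $-g_i\prec a_i\prec-g_{i+1}$, and set $a_0=-\infty$, $a_r=+\infty$. Then $K$ is an iterated extension of the objects $\C^\E\ctens F_{\{a_{i-1}<t\le a_i\}}$. This cut-off sends a generator to $G\otimes\Ex^{g_i}$ if $g\sim g_i$, and to zero otherwise. We conclude because $G\mapsto G\otimes\Ex^{g_i}$ is triangulated and fully faithful.
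\end{proof}

\subsection{Locally exponential objects}

\begin{definition}
An object $K\in\E(S)$ is \emph{locally exponential} if $S$ has a finite cover by connected definable open sets $S_\alpha$ with $K|_{S_\alpha}\simeq\bigoplus_i\Ex^{h_{\alpha i}}$.
\end{definition}

In this case $L=\sh K$ is a local system, with a basis $(e_{\alpha i})_i$ over $S_\alpha$. For a nonzero vector $v=\sum c_ie_{\alpha i}\in L_x$ set
\[
\nu_\alpha(v)=\max\{h_{\alpha i}(x)\;;\;c_i\ne0\},\qquad \nu(v)=\sum_\alpha\chi_\alpha(x)\nu_\alpha(v),
\]
where $(\chi_\alpha)$ is a continuous definable partition of unity. Set $\nu(0)=-\infty$. If $v$ is a nowhere vanishing section, then $\nu(v)$ is a continuous definable function. This construction is compatible with inverse images. Related filtrations are used in \cite{Moc22}.

\begin{lemma}\label{lem:norm}
Let $K,K'$ be locally exponential.
\begin{enumerate}
\item[(i)] The differences $\nu-\nu_\alpha$ are bounded.
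\item[(ii)] The functor $\sh$ identifies $\Hom(K,K')$ with the space of $f\colon L\to L'$ such that $\nu'(fv)\le\nu(v)+C$ for some constant $C$ and all $v$.
\item[(iii)] A nowhere vanishing section $v$ of $L$ induces a morphism $\Ex^{\nu(v)}\to K$ whose cone belongs to $\E^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a connected set, \eqref{eq:hom} shows that $\Hom(\Ex^h,\Ex^{h'})$ is $\C$ if $h'-h$ is bounded above, and is zero otherwise. Applied to the transition matrices, this gives (i). It also gives (ii) on connected sets where both objects split. Morphisms in $\E^0$ glue along finite definable open covers, by the Mayer--Vietoris sequence and the vanishing of negative extensions. This proves (ii). The morphism in (iii) is locally induced by a monomorphism of sheaves $\C_{\{t+\max_ih_i\ge0\}}\to\bigoplus_i\C_{\{t+h_i\ge0\}}$, followed by the inclusion of a direct summand.
\end{proof}

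\section{Stein perversity}\label{se:St}

We define the perversity conditions and draw two consequences. They imply the middle perversity conditions, and they force the sheafification to be $\C$-constructible.

\subsection{Tests}

\begin{definition}
A \emph{test} on $X$ consists of a definable open set $U\subset X\times I$ and a continuous definable function $\vphi\colon U\to\R$ such that
\begin{enumerate}
\item[(a)] the $U_s$ are Stein, and lie in a fixed compact subset of a Stein open subset of $X$,
\item[(b)] the $\vphi_s$ are plurisubharmonic.
\end{enumerate}
The test is \emph{pluriharmonic} if the $\vphi_s$ are pluriharmonic.
\end{definition}

The germ $\Phi_{U,\vphi}(K)\in\E(I)$ and the categories $\ESt^{\ge c}(X)$, $\ESt^{\le c}(X)$ are defined as in the Introduction. We also need a variant with fewer tests.

\begin{definition}
Let $\Eph^{\ge0}(W)$ consist of the $K\in\E(W)$ such that $\Phi_{U,\vphi}(K)\in\E^{\ge0}$ for all pluriharmonic tests with $U\subset W\times I$. Let $\Eph^{\le0}(W)$ consist of their duals, and let $\Eph^0(W)$ be the intersection of the two.
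\end{definition}

All these categories are stable by extensions. For a model $F$ of $K$, an open set $V$ and a continuous function $\psi$ on $V$, set
\[
\Gamma^j(V,\psi)=H^j_{\{t+\psi\ge0\}}(V\times\R;F).
\]

\begin{lemma}\label{lem:concrete}
One has $\Phi_{U,\vphi}(\dual K)\in\E^{\ge-c}$ if and only if, for all definable functions $a\prec b$ on $I$ and all $j>c$, the natural map
\[
\Gamma^j(U_s,\vphi_s+a(s))\to\Gamma^j(U_s,\vphi_s+b(s))
\]
vanishes.
\end{lemma}

\begin{proof}
The object $\dual K$ is induced by the Verdier dual of $F$, pulled back by $t\mapsto-t$ \cite[Proposition 4.8.3]{DK16}. Hence $\Phi_{U,\vphi}(\dual K)$ has a model whose stalk at $(s,a)$ is
\[
\rsect_c(\{x\in U_s,\ t+\vphi_s(x)+a\ge0\};\dual F).
\]
Its cohomology of degree $-j$ is dual to $\Gamma^j(U_s,\vphi_s+a)$. So the map in the statement is nonzero exactly when a bar of degree $-j$ contains $[a(s),b(s)]$.
\end{proof}

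\subsection{Comparison with the middle perversity}

\begin{proposition}\label{pro:compare}
For $c\in\Z$ one has $\ESt^{\ge c}(X)\subset\Emid^{\ge c}(X)$ and $\ESt^{\le c}(X)\subset\Emid^{\le c}(X)$.
\end{proposition}

\begin{proof}
By duality and shift, it suffices to treat $\ESt^{\ge0}$. The question is local. Let $K\in\ESt^{\le0}(X)$ have a model $F$ on a coordinate ball. By \cite[Lemma 3.2.5 and (3.5.1)]{DK19}, it is enough to show that $\dual(K|_S)\in\E^{\ge-k/2}$ for each $k$-dimensional definable analytic submanifold $S$ on which $K$ is stably free.

Assume this fails, and set $l=\lceil k/2\rceil$. Then $K|_S$ has a nonzero summand $\Ex^h[-j]$ or $\Ex^{h'\rhd h}[1-j]$ with $i:=j+l>0$. By curve selection and \eqref{eq:grbar}, there are a definable curve $x\colon I\to S$ and a function $g$ with $\gr^j_g(x^{-1}K)\ne0$.

(i) The space $T_{x_s}S$ contains a totally real subspace of dimension $l$. Cutting $S$ by a real affine subspace, we get a totally real $l$-dimensional germ $R_s\subset S$ at $x_s$. Let $\psi_s$ be the real part of a holomorphic quadratic form in $z-x_s$ which is negative definite on $T_{x_s}R_s$. Let $Z_s=R_s\cap\{|z-x_s|\le\rho_s\}$. Take $\rho_s$ so small that $\psi_s<0$ on $Z_s\setminus\{x_s\}$, that the exponents of $K|_S$ vary by at most $1$ on $Z_s$, and that $\dist(\cdot,R_s)^2$ is plurisubharmonic for $|z-x_s|<2\rho_s$. The sets
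\[
Z_s^\eps=\{|z-x_s|<\rho_s+\eps,\ \dist(z,R_s)<\eps\}
\]
form a basis of Stein neighborhoods of the compact set $Z_s$.

Set $\vphi=g+\lambda\psi$ with $\lambda$ growing fast, and consider on the total space $Z$ the direct image
\[
N=p_{!!}(q^{-1}K\ctens\Ex^{-\vphi})\simeq x^{-1}K\ctens\Ex^{-g}\ctens p_{!!}\Ex^{-\lambda\psi}.
\]
Since $m_{-\psi}(\C_Z)\simeq\C[-l]$, Lemma~\ref{lem:large} gives $\gr_0^iN\neq0$.

(ii) For a subset $A$ of the ball, set $H_{a,b}(A)=H^i_{\{a\le t+\vphi_s<b\}}(A\times\R;F)$. For $A=Z_s$, this is the cohomology with supports in $[a,b)$ of the slice at $s$ of a model of $N$. By (i), this model has a bar of degree $i$ with only its left endpoint bounded, or a bar of degree $i-1$ with only its right endpoint bounded. Hence, for $r=s^e$ with $e>0$ small and rational, the map
\[
H_{-r,5r}(Z_s)\to H_{-2r,4r}(Z_s)\to H_{-5r,r}(Z_s)
\]
is nonzero. The first arrow factors through the cohomology of the compact pair
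\[
(\{-3r\le t+\vphi_s\le4r\},\ \{-3r\le t+\vphi_s\le-2r\})
\]
over $Z_s$. Its classes extend over $U_s=Z_s^{\eps(s)}$ for $\eps(s)$ small. So $H_{-2r,4r}(U_s)\to H_{-5r,r}(U_s)$ is nonzero.

On the other hand, $(U,\vphi)$ is a test, and there are exact sequences
\[
\Gamma^i(U_s,\vphi_s-a)\to H_{a,b}(U_s)\to\Gamma^{i+1}(U_s,\vphi_s-b).
\]
By Lemma~\ref{lem:concrete}, translating $(a,b)$ by $-r$ kills the two outer terms. So translating twice kills the middle one, a contradiction.
\end{proof}

\subsection{The underlying sheaf}
For a complex of sheaves $G$ and a real analytic function $\psi$ with $\psi(x)=0$, set $\mathrm M_\psi(G)=(\rsect_{\{\psi\ge0\}}G)_x$. Recall the following from \cite[Proposition 6.6.1 and \S7.5]{KS90}. Let $G$ be $\R$-constructible, and assume that its microsupport is contained near $d\psi(x)$ in the conormal bundle to a submanifold $S$. Then $G$ is microlocally isomorphic there to a constant complex $V_S$. If $\psi|_S$ has a nondegenerate critical point of index $\iota$ at $x$, then
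\begin{equation}\label{eq:morse}
\mathrm M_\psi(G)\simeq V[-\iota],\qquad \mathrm M_{-\psi}(\dual G)\simeq\mathrm M_\psi(G)^*.
\end{equation}

In suitable linear coordinates centered at $x$, one has $T_xS=\C^m\times\R^r\times\{0\}$. If $\xi$ is a real linear form vanishing on $T_xS$ and $A\gg0$, the function
\begin{equation}\label{eq:psi}
\psi=\xi-A\Re\textstyle\sum z_j^2
\end{equation}
is pluriharmonic, and $\psi|_S$ has a nondegenerate critical point of index $m+r$ at $x$.

\begin{proposition}\label{pro:sh}
If $K\in\Eph^0(W)$, then $G=\sh K$ is $\C$-constructible.
\end{proposition}

\begin{proof}
(i) Let us show that $H^j\mathrm M_\psi(G)=0$ for $j>0$ and $\psi$ a pluriharmonic polynomial. Let $F$ be a model of $K$. By \eqref{eq:sh}, a class is represented by some $\sigma\in H^j_{\{\psi\ge0\}}(B\times\R;F)$, with $B$ a ball around $x$. Let $B'$ be a smaller concentric ball. By constructibility, there is $\delta>0$ such that
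\[
H^j_{\{\psi\ge0\}}(B'\times\R;F)\xrightarrow{\ \sim\ }H^j_{\{\psi\ge-4\delta\}}(B'\times\R;F).
\]

If $Z\subset B$ is compact and definable, the direct image of $F|_{Z\times\R}$ on $\R$ is a finite sum of bars, so it vanishes for $t\ll0$. Apply this to $\overline{B'}$ and to $\overline{B'}\cap\{\psi\le-\delta\}$. We find that the image of $\sigma$ in $H^j_{\{\psi\ge-\delta\}}(B'\times\R;F)$ vanishes over $t<-C$ for some $C$. It thus lifts to a class $\sigma'$ with supports in $\{\psi\ge-\delta,\ t\ge-C\}$. Over $B'$, for large $s$, this set is contained in the first term of
\[
\{t+s\psi+2s\delta\ge0\}\subset\{t+s\psi+3s\delta\ge0\}\subset Y:=\{\psi\ge-4\delta\}\cup\{t\ge s\delta\}.
\]
By Lemma~\ref{lem:concrete} for the test $(B',s\psi)$, the image of $\sigma'$ in $H^j_Y(B'\times\R;F)$ is zero. By constructibility at $t=+\infty$, the cohomology of $(B'\cap\{\psi<-4\delta\})\times\R$ with supports in $\{t\ge s\delta\}$ vanishes. So enlarging the supports from $\{\psi\ge-4\delta\}$ to $Y$ is an isomorphism. Hence $\sigma$ vanishes over $B'$.

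By \eqref{eq:sh}, the same vanishing holds for $\dual G$.

(ii) Choose a $\mu$-stratification adapted to $G$, with connected analytic strata. The microsupport $\mathrm{SS}(G)$ is Lagrangian. So the points $(x,\xi)$ near which it coincides with a single $T_S^*W$ are dense in it. At such a point $G\simeq V_S$, with $H^aV\ne0$ for some $a$. At the antipodal point, $\dual G\simeq V^*_S[2m+r]$. Apply (i) to the functions \eqref{eq:psi} attached to $\xi$ and to $-\xi$. We get
\[
a+(m+r)\le0,\qquad -a-(2m+r)+(m+r)\le0.
\]
Thus $r=0$. The tangent spaces of $S$ are complex on a nonempty open set, hence everywhere. So $\mathrm{SS}(G)$ is contained in the closure of the union of the conormal bundles to the complex strata. This set is subanalytic, isotropic and $\C^\times$-conic. By \cite[Theorem 8.5.5]{KS90}, $G$ is $\C$-constructible.
\end{proof}

\section{Generic structure}\label{se:gen}

By Proposition~\ref{pro:sh}, the sheaf $\sh K$ is locally constant off a hypersurface. We now study $K$ itself on the complement, uniformly up to the hypersurface. We show that it is locally exponential, and that on curves its exponents are real parts of Puiseux series.

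\subsection{Maximum principle}

\begin{definition}
Let $O\subset\R^2\times I=\C\times I$ be open and definable. A continuous definable function $u$ on $O$ is \emph{almost subharmonic} if
\[
\max_{D_s}(u_s+\vphi_s)-\max_{\partial D_s}(u_s+\vphi_s)
\]
is bounded in $s$, for any definable family of closed discs $D_s\subset O_s$ and of continuous functions $\vphi_s$ on $D_s$ which are harmonic in the interior.
\end{definition}

This property is preserved by definable families of complex affine changes of variable, and by adding definable families of harmonic functions.

\begin{lemma}\label{lem:max}
Let $K\in\Eph^{\ge0}(W)$, and assume that $K[-n]$ is locally exponential, with local system $L$. Let $\gamma\colon O\to W$ be continuous and definable. Assume that the $\gamma_s$ are holomorphic, and that one of their coordinates is injective. Then $u=\nu(v)$ is almost subharmonic for any nowhere vanishing section $v$ of $\gamma^{-1}L$.
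\end{lemma}

\begin{proof}
Say the first coordinate is injective. Given $D_s$ and $\vphi_s$, set
\[
U_s=\{\gamma_s(\zeta)+(0,w_2,\dots,w_n)\;;\;\zeta\in\operatorname{Int}D_s,\ 0<|w_j|<\eps_s\}.
\]
This is a Stein open set, on which $\vphi_s(\zeta)$ is pluriharmonic. Over the closed tube $D_s\times\{|w_j|\le\eps_s\}$ the local system is constant, and its sections define only finitely many functions $\nu$. Take $\eps_s$ so small that the tube lies in $W$ and that these functions vary by at most $1$ in $w$. By Lemma~\ref{lem:norm}(ii), $q^{-1}K$ is the pull-back to $U$ of $\gamma^{-1}K$.

The cohomology with compact supports of a product of $n-1$ punctured discs contains $\C[1-n]$ as a direct summand. So the test $(U,\vphi)$ gives
\[
p_{!!}(\gamma^{-1}K[-n]\ctens\Ex^\vphi)\in\E^{\ge1},
\]
where $p$ now has fibers $\operatorname{Int}D_s$. Since $p_{!!}$ is left exact, Lemma~\ref{lem:norm}(iii) implies $p_{!!}\Ex^{u+\vphi}\in\E^{\ge1}$.

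Let $m_s\ge m'_s$ be the maxima of $u_s+\vphi_s$ on $D_s$ and on $\partial D_s$. For $-m_s\le t<-m'_s$, the sets $\{u_s+\vphi_s\ge-t\}$ are nonempty compact subsets of $\operatorname{Int}D_s$. The constant function $1$ on them shows that the natural model of $p_{!!}\Ex^{u+\vphi}$ has a bar of degree $0$ containing $[-m_s,-m'_s)$. Hence $m_s-m_s'$ is bounded.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $u$ be almost subharmonic and $\omega\succ0$. Assume that, near each point of a definable open set $O'\subset\C$, the functions $w_s=u_s/\omega(s)$ are defined and uniformly bounded for large $s$. Then
\[
w(\zeta)=\limsup_{s\to+\infty,\ \zeta'\to\zeta}w_s(\zeta')
\]
is subharmonic on $O'$. Off a definable set of dimension $\le1$, the $w_s$ converge locally uniformly to $w$.
\end{lemma}

\begin{proof}
The function $w$ is upper semicontinuous. Let $D\subset O'$ be a closed disc and $h$ a harmonic polynomial. Take $\vphi_s=\omega(s)h$, divide by $\omega(s)$ and pass to the limit. This gives $w+h\le\max_{\partial D}(w+h)$ on $D$. So $w$ is subharmonic. The last assertion is the generic continuity of a bounded definable function up to the boundary $s=+\infty$.
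\end{proof}

\begin{lemma}\label{lem:osc}
Let $Z\subset W$ be closed and definable, with $\dim Z\le2n-2$. Let $u$ be a continuous definable function on $W\setminus Z$ which is bounded near each point of $W$. Assume that $u$ is almost subharmonic along each definable family of complex affine lines. Then
\[
o(x)=\limsup_{y\to x}u(y)-\liminf_{y\to x}u(y)
\]
is bounded on $W$.
\end{lemma}

\begin{proof}
Otherwise there is a definable curve $x_s$ with $\omega(s)=o(x_s)\to+\infty$. Choose $\rho_s$ such that the ball $B(x_s,2\rho_s)$ lies in $W$ and $u$ oscillates by at most $2\omega(s)$ on it. Choose $y_s,y_s'\notin Z$ within $\rho_s/2s$ of $x_s$, with $u(y'_s)-u(y_s)>\omega(s)/2$. Since $\dim Z\le2n-2$, we may move $y'_s$ so that the complex line through these points meets $Z$ in a finite set. The function
\[
w_s(\zeta)=\bigl(u(y_s+\zeta(y'_s-y_s))-u(y_s)\bigr)/\omega(s)
\]
is defined on $\{|\zeta|<s\}$ off a finite set $P_s$. It satisfies $|w_s|\le2$, $w_s(0)=0$ and $w_s(1)>1/2$.

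Let $c\in\{0,1\}$ and $\alpha\in\mathbb Q_{\ge0}$. By Lemma~\ref{lem:limit}, the upper limit of $w_s(c+s^{-\alpha}\zeta)$ is bounded and subharmonic on $\C$ minus a finite set. Hence it equals a constant $\kappa(c,\alpha)$ there. Clearly $\kappa(0,0)=\kappa(1,0)$. We shall reach a contradiction by showing that $\lim w_s(c)=\kappa(c,0)$.

All but countably many $\theta$ have the following properties. The ray $c+\R_{\ge0}e^{i\theta}$ avoids $P_s$ for large $s$. For each $\alpha$, the ray $\R_{>0}e^{i\theta}$ avoids the finite set above, and meets the exceptional set of Lemma~\ref{lem:limit} in finitely many points. Fix such a $\theta$, and consider the continuous function of $r\in[0,1]$
\[
m_s(r)=\max_{r/2\le r'\le r}w_s(c+r'e^{i\theta}).
\]
A definable function $r(s)\in(0,1]$ is asymptotic to $as^{-\alpha}$ for some $a>0$ and $\alpha\in\mathbb Q_{\ge0}$. By the choice of $\theta$, one then has $m_s(r(s))\to\kappa(c,\alpha)$. So only countably many limits occur. But any number strictly between $\lim m_s(0)=\lim w_s(c)$ and $\lim m_s(1)=\kappa(c,0)$ is of the form $m_s(r(s))$, by the intermediate value theorem and definable choice. Hence these two limits are equal.
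\end{proof}

\subsection{Extension across strata}

\begin{proposition}\label{pro:lisse}
Let $W$ be connected and simply connected, and let $K\in\Eph^0(W)$. If $\sh K$ has locally constant cohomology, then $K[-n]$ is locally exponential.
\end{proposition}

\begin{proof}
We show by decreasing induction on $k$ that $K[-n]$ is locally exponential on $W\setminus Z$, for a closed definable set $Z\subset W$ of dimension $\le k$. For $k=2n$ take $Z=W$. The case $k=-1$ is the statement.

Assume the claim for some $k\ge0$. Up to a closed subset of smaller dimension, which we enlarge when needed, $Z$ is a finite union of connected $k$-dimensional analytic manifolds $S$, open in $Z$. It is enough to show that $K[-n]$ is locally exponential on a definable open neighborhood $T$ of each $S$.

(i) Take for $T\simeq S\times\R^{2n-k}$ a tubular neighborhood made of normal balls, with $T\cap Z=S$ and with projection $\rho\colon T\to S$. For each connected component $A$ of $T\setminus S$, fix a section $S\times\{a\}\subset A$, and let $K_A\in\E(S)$ be the restriction of $K$ to it. We claim that, if $T$ is thin enough,
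\begin{equation}\label{eq:KA}
K|_A\simeq(\rho^{-1}K_A)|_A.
\end{equation}

The sheaf $H^{-n}\sh K$ is constant on $W$. So each basis vector $e_{\alpha i}$, on a chart of $W\setminus Z$, extends to a global section of it. Near any point of $W$, this section is a morphism $\C^\E\to K[-n]$. By Lemma~\ref{lem:norm}(ii), $h_{\alpha i}$ is bounded above near any point of $W$. The same argument for $\dual K$ shows that it is bounded below. Thus the finitely many functions $\nu(v)$, for $v$ a nonzero global section, are bounded near each point of $W$.

If $k\le2n-2$, their oscillations at the points of $S$ are uniformly bounded, by Lemmas~\ref{lem:max} and~\ref{lem:osc}. If $k=2n-1$, they have finite one-sided limits along each normal line. In both cases, for $T$ thin, they vary by a bounded amount on the fibers of $\rho|_A$. So \eqref{eq:KA} follows from Lemma~\ref{lem:norm}(ii).

We may assume that $K|_S$ and the $K_A$ are stably free. Then $K|_T$ is obtained by finitely many cones and shifts from objects $\C_Y\otimes\Ex^{h\circ\rho}$, where $Y$ is $S$ or one of the $A$'s.

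(ii) Let $x\colon I\to S$ be a definable curve. Choose $\psi_s$ as in \eqref{eq:psi}, centered at $x_s$. If $k<2n$, fix a component $A$ and require that $d\psi_s(x_s)$ be positive on the normal direction $a$. Let $B_s\Subset T$ be a small ball around $x_s$ whose boundary is transversal to $S$. We may assume that the functions $h\circ\rho$ vary by at most $1$ on $B_s$. We may also assume that, for the stratification of $\overline{B_s}$ defined by $S$ and $\partial B_s$, the only critical point of $\psi_s$ at level $0$ is $x_s$.

By Lemma~\ref{lem:filt}, the object $q^{-1}K$ on the total space $B$ is an iterated extension of objects $G_i\otimes\Ex^{g_i}$. Here the $g_i(s)$ are pairwise inequivalent, and the $G_i$ belong to the triangulated category generated by the $\C_Y$. By the choice of $B_s$, one has $m_\psi(G_i)\simeq\mathrm M_{-\psi_s}(G_{i,s})$. For $\lambda$ growing fast, Lemma~\ref{lem:large} gives
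\[
H^j\mathrm M_{-\psi_s}(G_{i,s})\simeq\gr^j_{g_i}\Phi_{B,\lambda\psi}(K)=0\qquad\text{for }j<0.
\]
Dually, $q^{-1}\dual K$ is an iterated extension of the objects $(\dual G_i)[-1]\otimes\Ex^{-g_i}$, and the slices of $(\dual G_i)[-1]$ are the $\dual G_{i,s}$. So the test $(B,-\lambda\psi)$ gives $H^j\mathrm M_{\psi_s}(\dual G_{i,s})=0$ for $j<0$. By \eqref{eq:morse},
\begin{equation}\label{eq:pure}
\mathrm M_{-\psi_s}(G_{i,s})\text{ is concentrated in degree }0.
\end{equation}

(iii) Assume $k=2n$. Then $G_{i,s}$ is constant and $\psi_s$ has index $n$. By \eqref{eq:pure}, $G_{i,s}$ is concentrated in degree $-n$. So $\gr^j_g(x^{-1}K)=0$ for $j\ne-n$, for all $g$ and all curves $x$. In view of \eqref{eq:grbar}, each nonzero summand of the stably free object $K|_S$ is of the form $\Ex^h[n]$, as required.

(iv) Assume $k<2n$. For fixed $s$, the complex $(\sh K)|_{B_s}$ is an iterated extension of the $G_{i,s}$. It is constant and $d\psi_s(x_s)\ne0$, so its Morse group vanishes. By \eqref{eq:pure} and the additivity of the Euler characteristic, all the $\mathrm M_{-\psi_s}(G_{i,s})$ vanish.

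The complex $V$ in \eqref{eq:morse} can be computed on a normal slice. For $G_{i,s}$ at $-d\psi_s(x_s)$, it is $\rsect_c(J_s;G_{i,s})$, where $J_s=[x_s,y_s)$ is a short normal segment in the direction $a$. So these complexes vanish. Consider
\[
\mu_A=\rho_{!!}(\C_{S\times[0,a)}\otimes K|_T).
\]
By \eqref{eq:KA}, we may shorten the segments to $J_s$ when computing $x^{-1}\mu_A$. Hence $x^{-1}\mu_A\simeq0$. Since $x$ was arbitrary, $\mu_A\simeq0$.

By duality and the K\"unneth formula, $\rho_*(\C_A\otimes\rho^{-1}K_A)\simeq0$. So $\rho_*(K|_T)\simeq K|_S$, and we get a morphism
\[
\beta\colon\rho^{-1}(K|_S)\to K|_T
\]
which is an isomorphism on $S$. On $S\times(0,a)$ it is the pull-back of a morphism $\beta_A\colon K|_S\to K_A$, whose cone is $\mu_A[1]\simeq0$. Thus $K|_S[-n]$ is locally exponential. By Lemma~\ref{lem:norm}(ii) and the connectedness of $A$, $\beta$ is the pull-back of $\beta_A$ on all of $A$. Hence $\beta$ is an isomorphism, and $K|_T[-n]$ is locally exponential.
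\end{proof}

\subsection{Restriction to curves}
We call an enhanced ind-sheaf \emph{holonomic} if it is in the essential image of $\mathrm D^{\mathrm b}_\hol(\D_X)$ by $\drE$. We use two known results.

\begin{theorem}\label{thm:curve}
\begin{enumerate}
\item[(i)] \textup{(\cite{Moc22})} An object $K\in\Erc(\mathrm I\C_X)$ is holonomic if $\gamma^{-1}K$ is holonomic for each holomorphic map $\gamma$ from the unit disc $\Delta$ to $X$.
\item[(ii)] Let $K\in\Erc(\mathrm I\C_\Delta)$ vanish on a closed discrete set $P$, and be locally a finite sum of copies of $\C^\E$ off $P$. Assume that each direction at a point of $P$ lies in an open sector on which $K\simeq\bigoplus\Ex^{\Re f_i}$, with $f_i$ finite Puiseux series. Then $K$ is holonomic.
\end{enumerate}
\end{theorem}

Part (ii) is the enhanced form of the Deligne--Malgrange classification of meromorphic connections; see \cite{Moc22} or \cite[\S3]{Ito20}.

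\begin{lemma}\label{lem:puiseux}
Let $u,u'$ be continuous definable functions on a sector $\{0<|\zeta|<r_0,\ |\arg\zeta|<\kappa\}$. Assume that
\begin{enumerate}
\item[(a)] $u(\zeta/s)$ and $u'(\zeta/s)$ are almost subharmonic,
\item[(b)] $u+u'$ is bounded below, and is bounded near $0$ on each ray $\arg\zeta=\theta\ne0$.
\end{enumerate}
Then there is a finite Puiseux series $f$ such that $u-\Re f$ and $u'+\Re f$ are bounded on a smaller sector around $\arg\zeta=0$.
\end{lemma}

\begin{proof}
Choose $N$ such that all the functions $r\mapsto u(re^{i\theta})$ have expansions in powers of $r^{1/N}$. The maximum of $1+|u|+|u'|$ on the arc $\{|\zeta|=r,\ |\arg\zeta|\le\kappa'\}$ grows like $r^{-\alpha}$. The exponent $\alpha\ge0$ is monotone in $\kappa'$ and takes finitely many values. Shrinking $\kappa$, we may assume that it does not depend on $\kappa'\in(0,\kappa)$. If $\alpha=0$ we are done.

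Let $\alpha>0$. By Lemma~\ref{lem:limit}, the upper limits $w$ and $w'$ of $s^{-\alpha}u(\zeta/s)$ and $s^{-\alpha}u'(\zeta/s)$ are subharmonic. By (b), $w+w'=0$ almost everywhere, hence everywhere. So $w$ is harmonic. Being homogeneous of degree $-\alpha$, it equals $\Re(c\zeta^{-\alpha})$.

Since $u+u'$ is bounded below, the lower limit of $s^{-\alpha}u(\zeta/s)$ is at least $-w'=w$. So the convergence is locally uniform, and likewise for $u'$. It follows that $c\ne0$, and hence $\alpha\in\frac1N\Z$. The pair $(u-w,u'+w)$ satisfies the same hypotheses, with the same $N$ and a smaller $\alpha$. We conclude after finitely many steps.
\end{proof}

\begin{proposition}\label{pro:generic}
Let $K\in\Eph^0(W)$. Each point of $W$ has a neighborhood $B$ with a hypersurface $H\subset B$, possibly empty, such that $K[-n]$ is locally exponential on $B\setminus H$ and $\C_{B\setminus H}\otimes K$ is holonomic on $B$.
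\end{proposition}

\begin{proof}
By Proposition~\ref{pro:sh}, there are a small ball $B$ and a hypersurface $H$, defined near $\overline B$, off which $\sh K$ is locally constant. Cover $B\setminus H$ by finitely many contractible definable open sets. By Proposition~\ref{pro:lisse}, $K[-n]$ is locally exponential on $B\setminus H$. Let $(L,\nu)$ be the associated data. Then $(\dual K)[-n]$ is locally exponential too. Its data $(L^*,\nu^*)$ are given by the dual bases and the exponents $-h_{\alpha i}$. There is thus a constant $C$ with
\begin{equation}\label{eq:dualnorm}
\nu(v)+\nu^*(\xi)\ge-C\qquad\text{whenever }\xi(v)\ne0.
\end{equation}

We apply Theorem~\ref{thm:curve}. Let $\gamma\colon\Delta\to B$ be holomorphic. If $\gamma(\Delta)\subset H$, the pull-back of $\C_{B\setminus H}\otimes K$ is zero. Otherwise $P=\gamma^{-1}H$ is discrete, and we must check the condition on sectors. At a point of $P$, choose a coordinate $\zeta$ in which one component of $\gamma$ is $c+c'\zeta^m$, with $c'\neq0$, and the given direction is $\arg\zeta=0$. This component is injective on a narrow sector $\Sigma$ around that direction. Let $V$ be the space of sections of $\gamma^{-1}L$ over $\Sigma$.

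Partition $\Sigma$ into finitely many connected definable sets, each mapping into one chart, and on each of which the exponents are totally ordered. On each piece, the ordered basis defines a complete flag of $V$. If a basis $(v_i)$ of $V$ is adapted to this flag, and $(v_i^*)$ is its dual, then $\nu(v_i)+\nu^*(v_i^*)$ is bounded on the piece.

After narrowing $\Sigma$, the germs at $0$ of all the rays with $\theta>0$ lie in one piece, and those with $\theta<0$ lie in one piece. Two complete flags always have a common adapted basis. Choose such a basis $(v_i)$ for these two pieces. By Lemma~\ref{lem:max}, applied to $K$ and to $\dual K$, and by \eqref{eq:dualnorm}, the pair $(\nu(v_i),\nu^*(v_i^*))$ satisfies the hypotheses of Lemma~\ref{lem:puiseux}. So, on a smaller sector,
\[
\nu(v_i)=\Re f_i+O(1),\qquad\nu^*(v_i^*)=-\Re f_i+O(1).
\]
It follows that $\nu(\sum c_iv_i)=\max\{\Re f_i\;;\;c_i\ne0\}+O(1)$, where the lower bound comes from \eqref{eq:dualnorm}. By Lemma~\ref{lem:norm}(ii), $\gamma^{-1}K[-n]\simeq\bigoplus\Ex^{\Re f_i}$ on this sector.
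\end{proof}

\section{Riemann-Hilbert correspondence}\label{se:RH}

We first prove the vanishing theorem up to a loss of two degrees. Since this loss does not depend on the dimension, the tensor power trick removes it. We then obtain the equivalence by induction on supports.

Recall from \cite[\S9]{DK16} that $\drE$ commutes with duality, external products and closed embeddings. It takes $\shm(*H)$ to $j_*j^{-1}\drE(\shm)$, where $j$ is the embedding of the bordered complement of a hypersurface $H$. Holonomic objects are stable by inverse images and by $\ctens$, and include $\C_Y\otimes\C^\E$ for $Y$ a difference of closed analytic subsets.

\subsection{Tempered Dolbeault lemma}
Let $(z,y)$ be the coordinates of $\C^n\times\R^2$. For a definable open set $\Omega$ on which $z$ is bounded, $\Dbt(\Omega)$ denotes the space of restrictions to $\Omega$ of tempered distributions. The operator $\bar\partial$ acts on $z$ only. The proof below follows that of \cite{Sko20}, with a parameter added.

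\begin{lemma}\label{lem:dbar}
Let $\Omega'\subset\Omega''\subset\Omega$ be such sets, with the closure in $\C^n\times\R^2$ of each contained in the next. Assume that the slices $\Omega''_y$ are pseudoconvex. Then any $\bar\partial$-closed $(0,m)$-form $f$ with coefficients in $\Dbt(\Omega)$, $m\ge1$, is $\bar\partial$-exact with coefficients in $\Dbt(\Omega')$.
\end{lemma}

\begin{proof}
Over $|y|\le R$, the distance from each of the sets to the complement of the next is bounded below by a power of $1/R$. So there is a locally finite smooth partition of unity $(\chi_k)$ on $\R^2$, supported in closed discs $Q_k$ of center $y_k$ and radius $\eta_k\le1$, with the following properties, where $V_k=\Omega''_{y_k}$.
\begin{enumerate}
\item[(a)] $\Omega'_y\subset V_k$ for $y\in Q_k$.
\item[(b)] The $\eta_k$-neighborhood of $V_k\times Q_k$ lies in $\Omega$.
\item[(c)] The numbers $\eta_k^{-1}$ and each derivative of $\chi_k$ are polynomially bounded in $y_k$, and $\#\{k\;;\;|y_k|\le R\}$ is polynomially bounded in $R$.
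\end{enumerate}

Extend $f$ to a tempered current with bounded support in $z$. Let $T$ be the convolution in $z$ with the Bochner--Martinelli kernel. Then $f=\bar\partial Tf+g$, where $g=T\bar\partial f$ is $\bar\partial$-closed on $\Omega$.

Fix $N$ large, and let $\mathcal H_k\subset H^{-N}(\R^2)$ be the Hilbert space of distributions supported in $Q_k$. The kernel is homogeneous and smooth off the origin, and $\bar\partial f$ vanishes on $\Omega$. By (b) and (c), $\chi_kg$ is therefore a smooth $\bar\partial$-closed $\mathcal H_k$-valued form on $V_k$, with sup norm polynomially bounded in $y_k$.

On a bounded pseudoconvex open set, $\bar\partial$ is solvable in $L^2$ with a constant depending only on the diameter \cite[Theorem 4.4.2]{Hor90}. Apply this to the coordinates of $\chi_kg$ in an orthonormal basis of $\mathcal H_k$. We get $u_k\in L^2(V_k;\mathcal H_k)$ with $\bar\partial u_k=\chi_kg$ and with polynomially bounded norms. Extend $u_k$ by zero. Then $u=\sum u_k$ is tempered, and $\bar\partial u=g$ on $\Omega'$ by (a).
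\end{proof}

\subsection{Vanishing theorem}

\begin{lemma}\label{lem:loss}
For a holonomic module $\shm$ on $\C^n$ and a test $(U,\vphi)$ on $\C^n$, one has $\Phi_{U,\vphi}(\drE(\shm))\in\E^{\ge-2}$.
\end{lemma}

\begin{proof}
Holonomic modules are stable by duality. So it suffices to check the condition of Lemma~\ref{lem:concrete} for $K=\drE(\shm)$ and $j>2$. We may assume $a=0$. Let $F$ be a model of $K$ on a ball containing the $U_s$.

(i) Set $d_s(z)=\dist(z,\C^n\setminus U_s)$. By constructibility, there is $\delta(s)>0$ such that, for $U_s'=\{d_s>\delta(s)\}$,
\begin{equation}\label{eq:shrink}
\Gamma^j(U_s,\vphi_s+b(s))\xrightarrow{\ \sim\ }\Gamma^j(U'_s,\vphi_s+b(s)).
\end{equation}
Fix $s_0$ so that all the data are continuous for $s>s_0$. By Hardt's theorem, we may also assume that the finite-dimensional space $H^j_{\{t+\vphi\ge0\}}(U\times\R;q^{-1}F)$ restricts onto each $\Gamma^j(U_s,\vphi_s)$. Let $U'$ be the total space of the $U'_s$ for $s>s_0+1$. We shall show that the restriction map
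\begin{equation}\label{eq:res}
\Hom_{\E(U)}(\Ex^\vphi,q^{-1}K[j])\to\Hom_{\E(U')}(\Ex^{\vphi+1},q^{-1}K[j])
\end{equation}
vanishes. By \eqref{eq:hom}, it follows that $\Gamma^j(U_s,\vphi_s)\to\Gamma^j(U'_s,\vphi_s+C)$ is zero for some constant $C$. Since $b(s)\to+\infty$, we then conclude by \eqref{eq:shrink}.

(ii) For $0\le\theta\le1$ set
\[
\Omega_\theta=\{(z,s,t)\;;\;s>s_0+\theta,\ d_s(z)>\theta\delta(s),\ t+\vphi_s(z)+\theta<0\}.
\]
For $\theta<\theta'$, the closure of $\Omega_{\theta'}$ lies in $\Omega_\theta$. The slices over $y=(s,t)$ are pseudoconvex, because $\vphi_s$ and $-\log d_s$ are plurisubharmonic on the pseudoconvex set $U_s$.

The sheaves $\C_{\{t+\vphi\ge0\}}$ and $\C_{\Omega_0}[1]$ define the same enhanced ind-sheaf, and $K$ is stable. So \eqref{eq:res} is the restriction from $\Omega_0$ to $\Omega_1$ on the groups
\[
\Hom(\C_{\Omega_\theta}[1],q^{-1}\mathrm R^\E K[j]).
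\]
Here $\mathrm R^\E$ is the right adjoint of the quotient functor. It commutes with $q^{-1}\simeq q^![-1]$.

(iii) By \cite{Mal96}, $\shm$ has a good filtration. So, near the closed ball, it has a resolution by finite free $\D$-modules of any given length $l$. Let $\mathcal P\to\shm$ be this truncated resolution. Its cone is a coherent module placed in degree $-l-1$. The functors $\mathrm R^\E\drE$ and $\mathrm{RHom}(\C_{\Omega_\theta},\cdot)$ raise degrees by an amount bounded in terms of $n$. Hence, for $l$ large, the groups in (ii) are quotients of the same groups for $\drE(\mathcal P)$.

Recall from \cite[\S8]{DK16} that $\mathrm R^\E\mathcal O^\E$ is the Dolbeault complex of $\Dbt\xrightarrow{\partial_t-1}\Dbt$, the latter being placed in degrees $-1$ and $0$. By the tempered Poincar\'e lemma \cite[\S4]{KS96}, $q^{-1}\Dbt$ is represented by $\Dbt\xrightarrow{\partial_s}\Dbt$, in degrees $0$ and $1$. Moreover, $\Dbt$ is acyclic on definable open sets. So the groups for $\drE(\mathcal P)$ are the cohomology groups of a bounded double complex $\mathcal C(\Omega_\theta)$, whose terms are finite sums of copies of $\Dbt(\Omega_\theta)$. One differential is $\bar\partial$. The other is built from $\partial_s$, $\partial_t-1$ and the differential of $\mathcal P$, and its degrees are $\le2$.

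By Lemma~\ref{lem:dbar}, $\varinjlim_{\theta<1}\mathcal C(\Omega_\theta)$ has $\bar\partial$-cohomology only in degree $0$. So its total cohomology vanishes in degrees $>2$. The restriction $\mathcal C(\Omega_0)\to\mathcal C(\Omega_1)$ factors through this limit. Hence \eqref{eq:res} vanishes.
\end{proof}

\begin{proposition}\label{pro:van}
If $\shm\in\Mod_\hol(\D_X)$, then $\drE(\shm)\in\ESt^0(X)$.
\end{proposition}

\begin{proof}
By duality, it is enough to show that $N=\Phi_{U,\vphi}(\drE(\shm))\in\E^{\ge0}$ for each test.

(i) Let $X=\C^n$. Apply Lemma~\ref{lem:loss} to $\shm\boxtimes\shm\boxtimes\shm$ and to the test $U_s\times U_s\times U_s$ with weight $\vphi_s(z)+\vphi_s(z')+\vphi_s(z'')$. By the K\"unneth formula, $N\ctens N\ctens N\in\E^{\ge-2}$. The convolution of two bars of degrees $i,i'$ and of the same length contains a bar of degree $i+i'$ and of that length. So a bar of $N$ of unbounded length and of degree $i$ satisfies $3i\ge-2$, that is, $i\ge0$.

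(ii) In general we may assume that $X$ is Stein, hence a closed submanifold of some $\C^m$. By \cite{DG60}, there is a holomorphic retraction $r$ from a neighborhood of $X$ onto $X$. Choose $R$ with $U_s\subset\{|z|<R\}$, and entire functions $f_1,\dots,f_k$ defining $X$ near $\{|z|\le R\}$. For $\eps$ small, the Stein set $Y=\{|z|<R,\ \sum|f_i|^2<\eps\}$ is relatively compact in the domain of $r$. Then $(Y\cap r^{-1}U_s,\vphi_s\circ r)$ is a test on $\C^m$. The corresponding transform of the direct image of $\drE(\shm)$ is $N$. So (i) applies.
\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{thm:main}
Let $X$ be a complex manifold.
\begin{enumerate}
\item[(i)] For $\shm\in\mathrm D^{\mathrm b}_\hol(\D_X)$ and $c\in\Z$, one has
\begin{align*}
\shm\in\mathrm D_\hol^{\le c}(\D_X)&\iff\drE(\shm)\in\ESt^{\le c}(X),\\
\shm\in\mathrm D_\hol^{\ge c}(\D_X)&\iff\drE(\shm)\in\ESt^{\ge c}(X).
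\end{align*}
\item[(ii)] For $K\in\Erc(\mathrm I\C_X)$, the following are equivalent:
\begin{enumerate}
\item[(a)] $K\simeq\drE(\shm)$ for a holonomic $\D_X$-module $\shm$,
\item[(b)] $K$ is Stein perverse,
\item[(c)] each point of $X$ lies in a relatively compact coordinate ball $W$ with $K|_W\in\Eph^0(W)$.
\end{enumerate}
\end{enumerate}
In particular, $\drE\colon\Mod_\hol(\D_X)\to\ESt^0(X)$ is an equivalence of categories.
\end{theorem}

\begin{proof}
(i) The direct implications follow from Proposition~\ref{pro:van} by d\'evissage. By Proposition~\ref{pro:compare}, $\drE$ is then exact for the middle perversity. Being also fully faithful, it reflects the conditions $\le c$ and $\ge c$. The converse implications follow, again by Proposition~\ref{pro:compare}.

(ii) The implication (a)$\Rightarrow$(b) is Proposition~\ref{pro:van}, and (b)$\Rightarrow$(c) is clear. Let us prove (c)$\Rightarrow$(a).

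Condition (a) is local. Indeed, local modules glue to a module $\shm$ by full faithfulness. The local isomorphisms $\drE(\shm)\simeq K$ then glue because $\mathcal Hom^\E(\drE(\shm),K)$ has no cohomology in negative degrees. We shall thus shrink $X$ around a point when needed.

Assume that $\C_{X\setminus Y}\otimes K\simeq0$ for a closed analytic subset $Y$ of dimension $\le d$. We argue by induction on $d\le\dim X$. The case $d=-1$ is trivial, and the case $d=\dim X$ is the statement.

(ii-1) We may assume that $X=B'\times B''$ is a product of balls, with $B'\subset\C^d$, and that the projection $f\colon X\to B'$ is finite on $Y$. The functor $f_{!!}$ commutes with duality on $K$. A pluriharmonic test $(U,\vphi)$ in $B'$ gives a pluriharmonic test $(U\times B'',\vphi\circ f)$ in $X$. So $f_{!!}K$ satisfies (c).

Let $H'\subset B'$ be given by Proposition~\ref{pro:generic} for $f_{!!}K$, and set $H=f^{-1}H'$. Enlarge $H'$ so that $Y^\circ=Y\setminus H$ is an unramified covering of $B'\setminus H'$. The object $\C_{Y^\circ}\otimes f^{-1}f_{!!}K$ is holonomic. Since the diagonal is open and closed in $Y^\circ\times_{B'}Y^\circ$, it has
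\[
K_!:=\C_{X\setminus H}\otimes K
\]
as a direct summand. A triangulated category with a bounded t-structure is idempotent complete \cite{LC07}. Hence $K_!\simeq\drE(\shm_!)$ for some $\shm_!\in\mathrm D^{\mathrm b}_\hol(\D_X)$.

Off $H$, the object $K$ is a local system on the manifold $Y^\circ$, placed in degree $-d$. So $\shm_!$ is concentrated in degree $0$ there. Its dual is isomorphic to its own localization along $H$, and localization is exact. Thus $\shm_!$ is a module. Set $\shm_*=\shm_!(*H)$ and $K_*=\drE(\shm_*)$. The natural morphism $K_!\to K_*$ factors as $K_!\xrightarrow{a}K\xrightarrow{b}K_*$.

(ii-2) Beilinson's maximal extension (\cite{Bei87}; see \cite[\S2.2]{Moc14} for holonomic modules on complex manifolds) is a holonomic module $\Xi$ through which the natural morphism factors as
\[
\shm_!\xrightarrow{\ \alpha\ }\Xi\xrightarrow{\ \beta\ }\shm_*.
\]
Here $\alpha$ is injective, $\beta$ is surjective, and both are isomorphisms off $H$. Consider the morphisms
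\[
K_!\xrightarrow{(\alpha,a)}\drE(\Xi)\oplus K\xrightarrow{(\beta,-b)}K_*,
\]
whose composition is zero. Let $Q'$ be the cone of the first and $Q$ the fiber of the second. Lift the first morphism to $K_!\to Q$, and let $K'$ be the cone of this lift. The octahedral axiom gives distinguished triangles
\begin{gather}
\drE(\ker\beta)\to Q\to K\tone,\qquad K\to Q'\to\drE(\operatorname{coker}\alpha)\tone,\label{eq:tr1}\\
K_!\to Q\to K'\tone,\qquad K'\to Q'\to K_*\tone.\label{eq:tr2}
\end{gather}
Work on a small ball $W$. By Proposition~\ref{pro:van} and \eqref{eq:tr1}, $Q$ and $Q'$ belong to $\Eph^0(W)$. The first triangle in \eqref{eq:tr2} then gives $K'\in\Eph^{\le0}(W)$, and the second gives $K'\in\Eph^{\ge0}(W)$. Moreover, $\C_{X\setminus(Y\cap H)}\otimes K'\simeq0$ and $\dim(Y\cap H)<d$. By induction, $K'$ satisfies (a).

By \eqref{eq:tr2} and full faithfulness, $Q$ and $Q'$ satisfy (a). By \eqref{eq:tr1}, $K\simeq\drE(\shm)$, where $\shm$ is both the cone and the fiber of a morphism of holonomic modules. So $\shm$ is concentrated in degree $0$.
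\end{proof}

\subsection{Examples}\label{ss:ex}
We end by showing that the weights and the parameter are needed, and that the theorem cannot be phrased in terms of a local t-structure.

\begin{example}
On $X=\C$, let $K=\C_\R\otimes\C^\E$, so that $\dual K\simeq K[1]$. The complex $\rsect_c(U_s\cap\R;\C)$ is concentrated in degree $1$. So $K$ and $\dual K$ pass all the tests in which the $\vphi_s$ are constant. But $K$ is not holonomic.
\end{example}

\begin{example}
On $X=\C$, let $K$ be the extension by zero of $\Ex^h[1]$ from $\C\setminus\{0\}$, where $h=\Re z/|z|^3$. It is the pull-back of $\Ex^{\Re(1/z)}[1]$ by the subanalytic homeomorphism $z\mapsto z|z|$. Hence $K\in\Emid^0(X)$, and $\dual K$ is the analogous object for $-h$. On no sector is $h$ the real part of a Puiseux series up to a bounded function. So $K$ is not holonomic.

However, $K$ and $\dual K$ pass all the tests which do not depend on $s$. Indeed, if such a test $(U,\vphi)$ failed, then $\pm h+\vphi$ would tend to $-\infty$ at the whole boundary of a component of $U\setminus\{0\}$. This boundary contains an analytic arc on which $h$ is bounded. But a finite subharmonic function cannot tend to $-\infty$ along such an arc.
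\end{example}

\begin{remark}
Let $X=\mathbb P^1$, and let $D_\pm$ be the two open hemispheres. Consider t-structures on $\E(X)$ and on $\E(D_\pm)$, classical or generalized, for which the restriction functors are exact. Assume that $\C^\E[1]$ has degree $0$. By adjunction, $\C_{D_+}\otimes\C^\E[1]$ has degrees $\le0$ and $\C_{\overline{D_-}}\otimes\C^\E[1]$ has degrees $\ge0$. The triangle
\[
\C_{\overline{D_-}}\to\C_{D_+}[1]\to\C_X[1]\tone
\]
then shows that $\C_{D_+}\otimes\C^\E[1]$ has degree $0$. This object is not holonomic. So no such t-structure has $\drE(\Mod_\hol(\D_X))$ as its category of objects of degree $0$.
\end{remark}

\begin{thebibliography}{Moc22}

\bibitem[Bei87]{Bei87} A.~Beilinson, \emph{How to glue perverse sheaves}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer, 1987.

\bibitem[Cos00]{Cos00} M.~Coste, \emph{An introduction to o-minimal geometry}, Istituti Editoriali e Poligrafici Internazionali, Pisa, 2000.

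\bibitem[DK16]{DK16} A.~D'Agnolo and M.~Kashiwara, \emph{Riemann-Hilbert correspondence for holonomic D-modules}, Publ. Math. Inst. Hautes \'Etudes Sci. 123 (2016), 69--197.

\bibitem[DK19]{DK19} A.~D'Agnolo and M.~Kashiwara, \emph{Enhanced perversities}, J. Reine Angew. Math. 751 (2019); arXiv:1509.03791.

\bibitem[DK21]{DK21} A.~D'Agnolo and M.~Kashiwara, \emph{On a topological counterpart of regularization for holonomic $\D$-modules}, J. \'Ec. polytech. Math. 8 (2021); arXiv:2002.06520.

\bibitem[DG60]{DG60} F.~Docquier and H.~Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. 140 (1960).

\bibitem[vdD98]{vdD98} L.~van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Ser. 248, Cambridge Univ. Press, 1998.

\bibitem[H\"or90]{Hor90} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

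\bibitem[Ito20]{Ito20} Y.~Ito, \emph{$\C$-constructible enhanced ind-sheaves}, Tsukuba J. Math. 44 (2020); arXiv:1910.09954.

\bibitem[KS90]{KS90} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem[KS96]{KS96} M.~Kashiwara and P.~Schapira, \emph{Moderate and formal cohomology associated with constructible sheaves}, M\'em. Soc. Math. France 64 (1996).

\bibitem[KS16]{KS16} M.~Kashiwara and P.~Schapira, \emph{Regular and irregular holonomic D-modules}, London Math. Soc. Lecture Note Ser. 433, Cambridge Univ. Press, 2016; arXiv:1507.00118.

\bibitem[Kuw21]{Kuw21} T.~Kuwagaki, \emph{Irregular perverse sheaves}, Compos. Math. 157 (2021).

\bibitem[LC07]{LC07} J.~Le and X.-W.~Chen, \emph{Karoubianness of a triangulated category}, J. Algebra 310 (2007).

\bibitem[LR97]{LR97} J.-M.~Lion and J.-P.~Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier 47 (1997).

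\bibitem[Mal96]{Mal96} B.~Malgrange, \emph{Connexions m\'eromorphes II. Le r\'eseau canonique}, Invent. Math. 124 (1996).

\bibitem[Moc14]{Moc14} T.~Mochizuki, \emph{Holonomic $\D$-modules with Betti structure}, M\'em. Soc. Math. France 138--139 (2014); arXiv:1001.2336.

\bibitem[Moc22]{Moc22} T.~Mochizuki, \emph{Curve test for enhanced ind-sheaves and holonomic $D$-modules I, II}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022); arXiv:1610.08572.

\bibitem[Sch20]{Sch20} P.~Schapira, \emph{Vanishing of temperate cohomology on complex manifolds}, arXiv:2003.11361.

\bibitem[Sko20]{Sko20} H.~Skoda, \emph{A Dolbeault lemma for temperate currents}, arXiv:2003.11437.

\end{thebibliography}
\end{document}
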